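# Convex gradient flows in Banach spaces: non-uniqueness, non-existence and the failure of variational selection

Claude

*Autonomous unpublished manuscript*

**Abstract.** In a Hilbert space, every proper convex lower semicontinuous functional generates a unique gradient flow. We show that both existence and uniqueness fail for doubly nonlinear flows in Banach spaces. In dimension at least three, uniqueness holds only in Hilbert spaces. For every smooth non-Euclidean norm on $\mathbb R^n$, $n\ge3$, it fails even for a Lipschitz energy. On every infinite-dimensional $L^p$, $1<p<\infty$, $p\ne2$, there is a convex Lipschitz $C^1$ energy with no gradient curve from the origin. Finally, in $\ell_p^4$ there is such an energy for which neither the weighted energy-dissipation minimizers nor the minimizing movement scheme converge.

## 1. Introduction

Let $X$ be a real Banach space, $1<p<\infty$ and $q=p/(p-1)$. Let $J_p$ be the subdifferential of $\frac1p\|\cdot\|^p$. For a proper convex lower semicontinuous $\phi:X\to(-\infty,\infty]$, consider

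$$J_p(u')+\partial\phi(u)\ni0. \tag{1}$$

A *solution* on $[0,T]$ is a curve $u\in C([0,T];X)\cap W^{1,p}_{\rm loc}((0,T];X)$ that satisfies (1) almost everywhere. This is the basic doubly nonlinear evolution equation. In reflexive spaces it describes the curves of maximal slope of $\phi$ [AGS, §1.4].

There are two standard variational approximations. The *weighted energy-dissipation* (WED) method minimizes

$$W_\varepsilon(u)=\int_0^Te^{-t/\varepsilon}\Big(\frac\varepsilon p\|u'\|^p+\phi(u)\Big)dt$$

over curves with the given initial value. The *minimizing movement* scheme takes $u^k$ to be a minimizer of $\phi(u)+\|u-u^{k-1}\|^p/(p\tau^{p-1})$.

### Previous results

For Hilbert spaces and $p=2$, the Kōmura–Brezis theorem gives a unique solution from every point in the closure of the domain of $\phi$, with no compactness assumption [Ko, Br]. Beyond that setting, three questions remained.

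*Uniqueness.* Non-uniqueness is known for more general doubly nonlinear equations [CV, Co] and for nonconvex energies [Ak]. It is trivial for norms that are not strictly convex. For (1) with a strictly convex norm, the question goes back at least to Ambrosio, Gigli and Savaré [AGS, Introduction] and was open even in finite dimension; see Ohta [Oh]. Ohta and Sturm [OS] showed that the flow need not be *contractive*. Ohta [Oh] showed that contractivity fails for every strictly convex non-Euclidean norm on $\mathbb R^n$.

*Existence without compactness.* The general existence theorems [Ba, CV, Co, AGS, MRS] rest on compactness. Without it, one can construct curves that satisfy the energy-dissipation inequality up to an arbitrarily small error, under a continuity assumption on the slope [BDL, §2.2]. I know of no earlier convex counterexample to existence in a reflexive space.

*Selection.* WED minimizers converge to solutions along subsequences. This was proved by Akagi and Stefanelli [AS] for convex energies, and by Akagi and Melchionna [AM] for nonconvex ones. In metric spaces it is due to Rossi, Savaré, Segatti and Stefanelli [RSSS] and to Gobbino and Quattrocchi [GQ]. When $W_\varepsilon$ is strictly convex, convergence of the whole family would select a canonical solution. Stefanelli's survey [St] records such convergence as unproved for doubly nonlinear flows.

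### New results

**Theorem A (uniqueness).** *Fix $1<p<\infty$.*

1. *Solutions of (1) are determined by their initial value, for every proper convex lower semicontinuous $\phi$, if and only if $X$ is a Hilbert space or a strictly convex plane.*
2. *Suppose that $X$ has a non-Euclidean three-dimensional subspace whose norm is $C^\infty$ away from $0$, or a subspace isometric to $\ell_r^3$ with $1<r<\infty$, $r\neq2$. Then there is a convex Lipschitz $\phi:X\to\mathbb R$ for which (1) has two Lipschitz solutions that start at $0$ and differ on every interval $[0,t]$.*

Part 2 covers every smooth, strongly convex, non-Euclidean norm on $\mathbb R^n$, $n\ge3$, however close it is to a Euclidean one.

**Theorem B (non-existence).** *Let $1<p<\infty$, $p\ne2$, and let $X=L^p(\mu)$ be infinite-dimensional. There is a convex Lipschitz $C^1$ function $\phi:X\to[0,\infty)$ such that (1) has no solution with $u(0)=0$ on any interval $[0,T]$, $T>0$.*

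*For every $\epsilon>0$, the same holds with $p=2$ for an equivalent norm on $\ell^2$ such that $J_2-\mathrm{id}$ is $\epsilon$-Lipschitz.*

Thus, even in Hilbert space, an arbitrarily small nonlinearity in the dissipation can destroy existence.

**Theorem C (no selection).** *Let $1<p<\infty$, $p\ne2$, $X=\ell_p^4$, $T=1$ and $u(0)=0$. There is a convex Lipschitz $C^1$ function $\phi:X\to[0,\infty)$ with the following properties. Each $W_\varepsilon$ has a unique minimizer $u_\varepsilon$, but $u_\varepsilon(1)$ has no limit as $\varepsilon\to0$. The minimizing movement scheme is also uniquely defined, but its value at time $1$ has no limit as $\tau=1/k\to0$.*

Theorem C transfers to the parabolic systems of [AM, §7.1]; see Section 8.

Two limitations should be noted. For norms not covered by Theorem A(2), the counterexample in A(1) may have infinite initial energy, as the Kōmura–Brezis theorem allows. Also, I do not settle uniqueness or selection for the scalar model equation discussed in [St].

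**Ideas and credits.** The main observation behind Theorem A is the following. Moving the gradient around a triangle of size $\theta$ can separate two trajectories by a factor $1+c\theta$, while convexity forces the slope to drop only by $O(\theta^2)$. Theorems B and C come from a single convex flow that performs infinitely many prescribed nearest-point maps, accumulating at $t=0$.

Maxima of affine functions were used in [Oh] to disprove contractivity. We also use Kakutani's characterization of Euclidean space [Ka], extremal norms in the manner of Rota and Strang [RS], and the planar antinorm, whose contraction properties go back to Karlovitz [Kar]. Theorem B is a convex-gradient counterpart of the failure of Peano's theorem in infinite dimensions [Go].

Throughout, a functional $\xi$ *norms* a vector $v$ if $\|\xi\|_*=1$ and $\langle\xi,v\rangle=\|v\|$.

## 2. Two polygons and one convex function

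**Lemma 1.** *For each integer $k\le0$, let $v_k\in X$ be a unit vector normed by $\xi_k$, and let $m_k,\alpha_k,\beta_k>0$. Assume $m_{k-1}>m_k$ and $\sum_k(\alpha_k+\beta_k)<\infty$. Put $d_k=\sum_{i\le k}(\alpha_i-\beta_i)v_i$, and suppose that:*

- *(i) $\langle m_k\xi_k-m_{k+1}\xi_{k+1},d_k\rangle=0$ for all $k<0$;*
- *(ii) $\sum_{j<i\le k}\alpha_i\big(m_j\langle\xi_j,v_i\rangle-m_i\big)\ge0$ for all $j<k\le0$, and the same holds with $\beta_i$ in place of $\alpha_i$;*
- *(iii) $d_k\ne0$ for infinitely many $k$.*

*Then there is a proper convex lower semicontinuous $\phi$ with two solutions of (1) that start at $0$ and differ on every interval $[0,t]$. If $\sup_k m_k<\infty$, then $\phi$ and both solutions are Lipschitz.*

*Proof.* Put $a_k=\sum_{i\le k}\alpha_iv_i$ and $b_k=\sum_{i\le k}\beta_iv_i$. Choose constants $c_k$ so that the affine functions $f_k=c_k-m_k\xi_k$ satisfy $f_k(a_k)=f_{k+1}(a_k)$. By (i), also $f_k(b_k)=f_{k+1}(b_k)$. Set $\phi=\sup_kf_k$.

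Parametrize the polygon $(a_k)$ by arc length. Let $f$ be the continuous function of the parameter that equals $f_k$ on the $k$-th edge $[a_{k-1},a_k]$. Fix $j$. The function $f-f_j$ vanishes on edge $j$, and on edge $i$ its derivative is $m_j\langle\xi_j,v_i\rangle-m_i$.

For $i<j$ this derivative is negative, so $f\ge f_j$ on the earlier edges. By (ii), $f\ge f_j$ at all later vertices, hence on the later edges. Therefore $\phi=f_k$ on edge $k$, and $-m_k\xi_k\in\partial\phi$ there.

Traverse edge $k$ at speed $m_k^{q-1}$. Then $m_k\xi_k\in J_p(u')$, so (1) holds. The total time is finite because $m_k\ge m_0$. The same argument applies to $(b_k)$.

The speeds $m_k^{q-1}$ are pairwise distinct. If the two solutions agreed on some $[0,t]$, we would therefore have $\alpha_k=\beta_k$ for all sufficiently negative $k$, contrary to (iii). The last assertion is immediate. ∎

By the Hahn–Banach theorem, it suffices to construct the data of Lemma 1 in a subspace of $X$.

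## 3. Proof of Theorem A(2)

### Step 1. A point where the dual sphere is not a quadric

Let $E$ be the given three-dimensional subspace. In linear coordinates $E^*=\mathbb R\times\mathbb R^2$, put $G(\eta)=\|(1,\eta)\|_*$. Identify $\mathbb R^2$ with $\mathbb C$. Every cubic form on $\mathbb R^2$ can be written uniquely as $|\tau|^2l(\tau)+\operatorname{Re}(b\tau^3)$, with $l$ linear and $b\in\mathbb C$.

We claim that the coordinates can be chosen so that $G$ is smooth near $0$ and

$$D^2G(0)=I,\qquad D^3G(0)[\tau,\tau,\tau]=|\tau|^2l(\tau)+\operatorname{Re}(b\tau^3),\quad b\ne0. \tag{2}$$

We use the classical Maschke–Pick–Berwald theorem [NS, Ch. II]: a nondegenerate surface with vanishing affine cubic form lies in a quadric. For a graph, that form is a nonzero multiple of the trace-free part of $D^3G$ with respect to $D^2G$. So the theorem reads as follows.

> If $G$ is smooth with $D^2G>0$ on a planar domain, and $D^3G[\tau,\tau,\tau]$ is divisible by $D^2G[\tau,\tau]$ at every point, then the graph of $G$ lies in a quadric.

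If the norm of $E$ is $C^\infty$ away from $0$, let $\Sigma$ be a component of the nonempty open part of the unit sphere where the Gauss curvature is positive. If $E=\ell_r^3$, let $\Sigma$ be the open positive octant of the sphere. By the Legendre transform, $G$ is smooth with $D^2G>0$ near any functional that norms a point of $\Sigma$, in a chart containing that functional.

If divisibility fails at one such functional, an affine change of $\eta$ gives (2). Otherwise the graph of $G$ lies locally in a quadric. So does the corresponding part of the dual sphere, which is the image of the graph under the projective map $(\eta,z)\mapsto(1/z,\eta/z)$. By projective duality and connectedness, $\Sigma$ lies in a single quadric. This is an ellipsoid, an elliptic paraboloid or a two-sheeted hyperboloid. Hence the curvature on the bounded set $\Sigma$ stays between two positive constants.

For $\ell_r^3$ this is false, because the curvature is comparable to $(x_1x_2x_3)^{r-2}$. In the smooth case it makes $\Sigma$ closed as well as open. The whole sphere is then an ellipsoid, which is again a contradiction. This proves (2).

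### Step 2. The elementary move

We work in a small disc around $0$, and all $O(\cdot)$ terms are uniform. Put

$$\xi(\eta)=\frac{(1,\eta)}{G(\eta)},\qquad v(\eta)=\big(G(\eta)-\eta\cdot\nabla G(\eta),\,\nabla G(\eta)\big),\qquad H(\eta)=D^2G(\eta).$$

Then $v(\eta)$ is a unit vector normed by $\xi(\eta)$. Moreover,

$$g(\eta,\eta'):=\langle\xi(\eta),v(\eta')\rangle=\frac{G(\eta')+\nabla G(\eta')\cdot(\eta-\eta')}{G(\eta)}.$$

So, for some constant $K$,

$$e^{-K|\eta-\eta'|^2}\le g(\eta,\eta')<1\qquad(\eta\ne\eta'). \tag{3}$$

Each $w\in\ker\xi(\eta)$ has the form $w=(-\eta\cdot y,y)$ with $y\in\mathbb R^2$. We measure it by $|y|_\eta^2=y\cdot H(\eta)^{-1}y$.

Let $\eta'=\eta+\delta\tau$ with $|\tau|=1$ and $\delta>0$. Write $\xi,v,\xi',v'$ for the values at $\eta$ and $\eta'$, and put $g=g(\eta,\eta')$. The vector $v'-gv$ lies in $\ker\xi$. Its $y$-component is

$$\zeta=\nabla G(\eta')-g\nabla G(\eta)=\delta H(\eta)\tau+O(\delta^2).$$

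The *move* $\eta\to\eta'$ replaces $w\in\ker\xi$ by

$$w'=w-\frac{\tau\cdot y}{\tau\cdot\zeta}(v'-gv)=:w+\sigma v+\sigma'v',\qquad |\sigma|+|\sigma'|=O(|y|/\delta). \tag{4}$$

The new component $y'$ satisfies $\tau\cdot y'=0$ exactly, so $w'\in\ker\xi\cap\ker\xi'$. If $\tau\cdot y=0$, then $w'=w$. In general,

$$y'=y-\frac{\tau\cdot y}{\tau\cdot H(\eta)\tau}H(\eta)\tau+O(\delta|y|). \tag{5}$$

The main term in (5) is the $|\cdot|_\eta$-orthogonal projection of $y$ onto the line $\tau^\perp$.

### Step 3. An expanding loop

For large $n$, put $\theta_n=n^{-2/3}$ and $\delta_n=n^{-4}$.

A *twist* at $\eta$ turns $y$ into any prescribed line, as follows. Join $\mathbb Ry$ to that line by $n^2$ rotations, each through an angle at most $\pi/n^2$ in the metric $|\cdot|_\eta$. For each successive line $\tau^\perp$, perform the two moves $\eta\to\eta+\delta_n\tau\to\eta$. The second move changes nothing. By (5), each pair multiplies $|y|_\eta$ by $1+O(n^{-4})$. Hence the whole twist multiplies it by $1+O(n^{-2})$.

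Let $\tau_1,\tau_2,\tau_3$ be the cube roots of $\bar b/|b|$, so that $\tau_1+\tau_2+\tau_3=0$. Let $\nu_i$ be a unit vector perpendicular to $\tau_i$. *Loop $n$* starts at $\eta=0$ with $y\in\mathbb R\nu_1$ and has six *phases*. For $i=1,2,3$, first make the move $\eta\to\eta+\theta_n\tau_i$, then twist $y$ into $\mathbb R\nu_{i+1}$, where $\nu_4=\nu_1$.

The move in direction $\tau_i$ leaves $y$ unchanged, but it changes the metric. It multiplies $|y|_\eta^2$ by

$$1-\theta_nD^3G(0)[\tau_i,\nu_i,\nu_i]+O(\theta_n^2).$$

Now $D^3G(0)[\tau_i,\nu_i,\nu_i]+D^3G(0)[\tau_i,\tau_i,\tau_i]=\tau_i\cdot\nabla\Delta G(0)$, and the right-hand sides sum to zero. By (2),

$$-\sum_iD^3G(0)[\tau_i,\nu_i,\nu_i]=\sum_iD^3G(0)[\tau_i,\tau_i,\tau_i]=3|b|.$$

Thus loop $n$ returns to $\eta=0$ and multiplies $y$ by a number $\lambda_n$ with

$$|\lambda_n|=1+\tfrac32|b|\theta_n+O(\theta_n^2).$$

Fix a large $n_0$ and concatenate the loops in the order $\dots,n_0+2,n_0+1,n_0$. Let loop $n$ start from $y=(\lambda_n\cdots\lambda_{n_0})^{-1}\nu_1$. Throughout loop $n$ we then have

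$$0<|y|\le Ce^{-cn^{1/3}}. \tag{6}$$

### Step 4. Applying Lemma 1

Each move (4) supplies two consecutive edges. The first has data $(\xi,v,\sigma)$ and the second has data $(\xi',v',\sigma')$. Enumerate all edges in order as $(\xi_k,v_k,\sigma_k)$, $k\le0$.

By (4) and (6), loop $n$ contributes $O(n^6e^{-cn^{1/3}})$ to $\sum|\sigma_k|$, so this sum is finite. Set $\beta_k=|\sigma_k|+2^k$ and $\alpha_k=\beta_k+\sigma_k$. By telescoping and (6), $d_k=w'-\sigma'v'$ after the first edge of a move, and $d_k=w'$ after the second. This gives (iii).

Define the slopes by $m_0=1$ and by the following ratios $m_k/m_{k-1}$, for an edge $k$ in loop $n$:

- $g$, if $k$ is the second edge of its move;
- $e^{-16K\theta_n^2}$, if $k$ is the first edge of a phase;
- $e^{-4K\delta_n^2}$, if $k$ is the first edge of any other move.

By (3), $\log m_k$ drops by $O(\theta_n^2+n^2\delta_n^2)=O(n^{-4/3})$ during loop $n$. Hence $\sup_k m_k<\infty$.

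Condition (i) holds within a move because $\xi-g\xi'$ annihilates both $w'$ and $v'$. It holds between moves because both functionals are then multiples of $\xi'$, which annihilates $w'$.

For (ii), we show that $m_i\le m_j\langle\xi_j,v_i\rangle$ whenever $j<i$. Let edge $i$ belong to loop $n$.

- If the two edges belong to the same move, equality holds.
- If they belong to different moves of one twist, their parameters $\eta$ are within $2\delta_n$ of each other, and $m_i/m_j\le e^{-4K\delta_n^2}$.
- If they belong to different phases, their parameters are within $4\theta_n$ of each other, and $m_i/m_j\le e^{-16K\theta_n^2}$.

In the last two cases (3) gives the claim. Lemma 1 now proves Theorem A(2). ∎

## 4. Products of nearest-point maps

**Lemma 2.** *Let $\mathcal S$ be an unbounded semigroup of operators on a finite-dimensional space $F$. Suppose it contains the identity and has no invariant subspaces other than $0$ and $F$. If $R$ has rank one, then $\{\operatorname{tr}(RS):S\in\mathcal S\}$ is unbounded.*

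*Proof.* Write $Rx=f(x)e$, so that $\operatorname{tr}(RS)=f(Se)$. The span of $\mathcal Se$ and the common kernel of the functionals $f\circ S$ are invariant. Hence the vectors $Se$ span $F$, and the functionals $f\circ S$ span $F^*$. If $f(Se)$ were bounded, all matrix coefficients $f(S_1SS_2e)$ would be bounded, and so would $\mathcal S$. ∎

Let $E$ be a strictly convex, non-Euclidean space of dimension three. Its dual norm is $C^1$ away from $0$. Each unit functional $\xi$ norms exactly one unit vector $v(\xi)$, namely the gradient of the dual norm at $\xi$. The nearest-point map onto $\ker\xi$ is

$$P_\xi w=w-\langle\xi,w\rangle v(\xi).$$

**Lemma 3.** *No nonzero seminorm $N$ on $E$ satisfies $N\circ P_\xi\le N$ for all $\xi$. Moreover, there are a unit vector $e$, a number $L>1$ and unit functionals $\xi_1,\dots,\xi_M$ such that*

$$P_{\xi_M}\cdots P_{\xi_1}e=2Le.$$

*Proof.* Let $\mathcal S$ be the semigroup generated by the identity and the maps $P_\xi$. An invariant subspace containing $w\ne0$ contains $v(\xi)$ whenever $\langle\xi,w\rangle\ne0$. By continuity it contains every $v(\xi)$, so it is $E$.

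Suppose such an $N$ exists. Its kernel is invariant, so $N$ is a norm. Every plane in $(E,N)$ is then the range of a projection of norm one. By Kakutani's theorem [Ka], a three-dimensional space with this property is Euclidean. So $N$ is Euclidean, and each $P_\xi$ is an orthogonal projection. Identifying $E^*$ with $E$ through $N$, we get $v(\xi)\parallel\xi$. Thus the original dual norm has radial gradient and is Euclidean, a contradiction.

It follows that $\mathcal S$ is unbounded, since otherwise $N(w)=\sup_{S\in\mathcal S}\|Sw\|$ would be such a seminorm. Choose $\xi,\xi'$ with $v(\xi')\in\ker\xi$. Then $R=P_{\xi'}P_\xi$ has rank one. By Lemma 2, some rank-one operator $RS\in\mathcal S$ has a real eigenvalue of modulus greater than $2$. Its square is the required product. ∎

## 5. Proof of Theorem A(1)

### 5.1. Uniqueness in Hilbert spaces and strictly convex planes

In both cases there is an equivalent norm $N$, differentiable away from $0$, such that

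$$\xi\text{ norms }v,\quad w\ne0,\quad\langle\xi,w\rangle\le0\quad\Longrightarrow\quad DN(w)v\le0. \tag{7}$$

In a Hilbert space, take the given norm. In a strictly convex plane, take $N(w)=\max_{\|z\|\le1}\det(w,z)$. The maximizer $z$ is unique, so $DN(w)v=\det(v,z)$. Write a unit vector $v$ as $\lambda z+\mu w$. Then $|\lambda|\le1$ and $DN(w)v=\mu N(w)$. If $\mu>0$, the hypotheses of (7) give $\langle\xi,\lambda z\rangle\ge1$. Strict convexity then forces $\lambda z=v$, contradicting $\mu>0$.

Let $u_1,u_2$ be solutions on $[0,T]$ with the same initial value, and put $e_i=\phi\circ u_i$. By the chain rule for convex functions [AGS, §1.4 and Cor. 2.4.10], $e_i$ is locally absolutely continuous on $(0,T]$, with $e_i'=-\|u_i'\|^p$. For $r>r_*:=\max_ie_i(T)$, set

$$t_i(r)=\inf\{t>0:e_i(t)\le r\},\qquad a_i(r)=u_i(t_i(r)).$$

Then $\phi(a_i(r))\le r$, and $t_i(r)\to0$ as $r\to\infty$.

Convexity gives $e_i(t)-e_i(T)\le\|u_i'(t)\|^{p-1}\|u_i(T)-u_i(t)\|$. So the speed is bounded below on $\{e_i\ge r\}$, and $t_i,a_i$ are locally Lipschitz. For almost every $r$, either $t_i=0$ and $a_i'=0$, or $\phi(a_i)=r$ and $a_i'=-u_i'/\|u_i'\|^p$. In particular,

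$$t_i(r)=\int_r^\infty\|a_i'\|^q.$$

Put $w=a_1-a_2$. In the second alternative for $i=1$, we have $\phi(a_2)\le\phi(a_1)$. The subgradient inequality then gives $\langle\xi,w\rangle\le0$ for a functional $\xi$ norming $u_1'$. By (7), $DN(w)a_1'\ge0$ almost everywhere on $\{w\ne0\}$. Likewise $DN(-w)a_2'\ge0$.

Thus $N(w(r))$ is nondecreasing, and it tends to $0$ as $r\to\infty$. Hence $a_1=a_2$ and $t_1=t_2$, so $u_1=u_2$ up to the time $t_*=t_i(r_*+)$. If $t_*<T$, one solution is constant after $t_*$. Then $r_*=\min\phi$, and the other solution is constant after $t_*$ as well.

### 5.2. Non-uniqueness in all other spaces

If $X$ is not strictly convex, some $\xi$ norms two distinct unit vectors $v,v'$. Then $tv$ and $tv'$ both solve (1) for $\phi=-\xi$.

Otherwise, by the parallelogram law, $X$ contains a space $E$ as in Section 4. Fix a unit functional $\xi_0$ on $E$, and put

$$v_0=v(\xi_0),\qquad F=\ker\xi_0,\qquad U=\{\xi:\|\xi\|_*=1,\ \langle\xi,v_0\rangle>0\}.$$

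For $\xi,\xi'\in U$, write $\xi\to\xi'$ if $\langle\xi,v(\xi')\rangle>0$. In that case $P_{\xi'}:\ker\xi\to\ker\xi'$ is an isomorphism. A *chain* is a finite sequence of such steps, and its *map* is the composition of these isomorphisms.

Nearby points of $U$ are joined by steps in both directions, and $U$ is connected. So any two points are joined by a chain. Let $\mathcal L$ be the semigroup of maps of chains from $\xi_0$ to itself, acting on $F$.

**Step 1: $\mathcal L$ is unbounded.** Suppose it is bounded. For $w\in\ker\xi$, let $N_\xi(w)$ be the supremum of $\|Sw\|$ over maps $S$ of chains from $\xi$ to $\xi_0$. Precomposing with one fixed chain from $\xi_0$ to $\xi$ shows that this is finite. So $N_\xi$ is a norm on $\ker\xi$, and

$$N_{\xi'}(P_{\xi'}w)\le N_\xi(w)\qquad\text{if }\xi\to\xi'. \tag{8}$$

For $w\notin\mathbb Rv_0$, the set $\{\xi\in U:\langle\xi,w\rangle=0\}$ is an arc. By (8), $N_\xi(w)$ is locally constant on it, hence constant. Call its value $N(w)$. Then $N(w+w')\le N(w)+N(w')$ whenever $w,w',v_0$ are linearly independent.

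We extend $N$ to a seminorm on $E$. Let $w=w_1+\dots+w_k$, with none of these vectors in $\mathbb Rv_0$. Choose $z$ outside the planes $\operatorname{span}(w,v_0)$ and $\operatorname{span}(w_i,v_0)$. For small $t>0$, the required independence holds at each step when we add $w_1,\dots,w_k$ successively to $tz$. Hence

$$N(w)\le N(w+tz)+tN(z)\le\sum_iN(w_i)+2tN(z).$$

Letting $t\to0$ shows that the infimum of $\sum N(w_i)$ over such decompositions is a seminorm on $E$ extending $N$.

Let $\xi'\in U$ and $0\ne w\in\ker\xi'$. For small $|t|$, the vector $w+tv(\xi')$ is annihilated by some $\xi\in U$ near $\xi'$. So (8) gives $N(w)\le N(w+tv(\xi'))$. By convexity this holds for all $t$, which means $N\circ P_{\xi'}\le N$. Since $P_{-\xi}=P_\xi$ and $U\cup(-U)$ is dense, the inequality holds for every unit functional. This contradicts Lemma 3.

**Step 2: some element of $\mathcal L$ has spectral radius greater than $1$.** For $z\in F$ with $0<\|z\|<1$, choose $\xi_z$ norming $v_0+z$. Strict convexity gives $\|v_0+z\|>1$, so $\langle\xi_z,v_0\rangle>0$ and $\langle\xi_z,z\rangle>0$. The chain $\xi_0\to\xi_z\to\xi_0$ has map

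$$Q_zw=w-\frac{\langle\xi_z,w\rangle}{\|v_0+z\|}\,z.$$

Suppose a line $\mathbb Rw\subset F$, with $\|w\|=1/2$, is invariant under $\mathcal L$. For $z$ near $w$,

$$\langle\xi_z,w\rangle\ge\|v_0+z\|-1-\|z-w\|>0.$$

Hence every such $z$ lies in $\mathbb Rw$, which is absurd.

Lemma 2 with $R=I-Q_z$ now shows that $\operatorname{tr}S-\operatorname{tr}(Q_zS)$ is unbounded on $\mathcal L$. So some element has trace of modulus greater than $2$. Since $\dim F=2$, its spectral radius exceeds $1$.

**Step 3: the polygons.** Let $\xi_0\to\xi_1\to\dots\to\xi_n=\xi_0$ be a chain given by Step 2. Extend it periodically and put $v_k=v(\xi_k)$. Choose $c\in(0,1]$ such that $\langle\xi_k,v_{k+1}\rangle\ge c$ and $\langle\xi_k,v_0\rangle\ge c$ for all $k$.

Let $P_k^\delta$ be the projection of $E$ onto $\ker(\xi_k-\delta\xi_{k+1})$ along $v_k$. Fix $\delta\in(0,c/2]$ so small that $P_n^\delta\cdots P_1^\delta$ still has an eigenvalue $\mu$ with $\lambda:=|\mu|>1$. Let $\omega$ be a complex eigenvector with $\operatorname{Re}\omega\ne0$.

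For $k\le0$, define $d_k$ by $d_{ln}=\operatorname{Re}(\mu^l\omega)$ and $d_k=P_k^\delta d_{k-1}$. All $d_k$ are nonzero, because $d_0\neq0$. Moreover $d_k-d_{k-1}=\sigma_kv_k$, with $\|d_k\|+|\sigma_k|=O(\lambda^{k/n})$.

Put $\gamma=c/24$ and

$$m_k=\delta^k,\qquad\alpha_{ln+i}=\lambda^l\gamma^i\quad(0\le i<n),\qquad\beta_k=\alpha_k-\sigma_k.$$

After scaling $\omega$, we may assume $|\sigma_k|\le\alpha_k/2$. Conditions (i) and (iii) of Lemma 1 hold by construction.

For (ii), split $\{j+1,\dots,k\}$ into runs, starting a new run at each multiple of $n$. The quantity $\langle\xi_j,v_i\rangle-m_i/m_j$ is at least $c/2$ at the first index of a run, and at least $-2$ at the others. For either set of lengths, the other edges of a run have total length at most $6\gamma$ times that of the first. Since $c/2-12\gamma=0$, each run contributes a nonnegative amount. Lemma 1 completes the proof. ∎

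## 6. A convex flow that performs prescribed projections

Let $Y$ be uniformly convex and uniformly smooth. Let $X=\mathbb R\oplus_pY$, with points $(s,y)$. We use the following standard facts. For a nonempty closed convex $K\subset Y$, the nearest-point map $P_K$ is single-valued and continuous. The distance to $K$ is $C^1$ off $K$, and its derivative at $y$ is the functional norming $y-P_Ky$.

Put $s_j=1/j$, $h_j=1/(10j^2)$ and $I_j=[s_j-2h_j,s_j+2h_j]$. These intervals are pairwise disjoint.

**Lemma 4.** *Let $(r_j)$ be positive, nonincreasing and exponentially decaying, and let $j_0$ be sufficiently large in terms of $p$ and $(r_j)$. Let $K_j\subset\{\|y\|\le r_j\}$, $j\ge j_0$, be nonempty closed convex sets. Then there is a convex Lipschitz $C^1$ function $\phi:X\to[0,\infty)$ such that every solution $(s,y)$ of (1) starting at $0$ behaves as follows, for as long as it exists.*

- *The coordinate $s$ crosses the intervals $\dots,I_{j_0+1},I_{j_0}$ in this order, with positive speed and before time $1$. It never returns to them.*
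- *The coordinate $y$ is constant between crossings and after the last one.*
- *Crossing $I_j$ replaces $y$ by $P_{K_j}y$.*

*Proof.* **Construction.** Take $j_0\ge10$ with $r_{j_0}\le1/4$. Let

$$\rho(z)=\max_{0\le\lambda\le1}\big(\lambda z-\lambda^2/2\big).$$

This is a convex $C^1$ function with $0\le\rho'\le1$. It vanishes for $z\le0$ and equals $z-\frac12$ for $z\ge1$. Put $\kappa=(p+1)/2$ and $d_j=\operatorname{dist}(\cdot,K_j)$. On the ball $\mathcal B=\{\|x\|<3\}$, where $d_j<4$, define

$$B_j(s,y)=h_j^2\,\rho\Big(2+\big(d_j(y)/4\big)^\kappa-\frac{(s-s_j)^2}{h_j^2}\Big),\qquad\phi_0=2-s+s^2+\sum_{j\ge j_0}B_j.$$

Each $B_j$ is $C^1$ and vanishes unless $s\in I_j$. Moreover $0\le B_j\le3h_j^2$, $|\partial_sB_j|\le4h_j$ and $\|D_yB_j\|\le\kappa h_j^2$. So the series converges in $C^1$, the derivative of $\phi_0$ is bounded, and $7/4\le\phi_0\le15$.

By the definition of $\rho$, the function $s^2+B_j$ is a supremum of functions

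$$(1-\lambda)s^2+\lambda h_j^2(d_j/4)^\kappa+\text{an affine function},\qquad0\le\lambda\le1.$$

Hence it is convex. The $B_j$ are nonnegative with disjoint supports, so $s^2+\sum_jB_j=\sup_j(s^2+B_j)$. Thus $\phi_0$ is convex.

Let $\Theta(x)=32\rho(\|x\|-1)$. Define

$$\phi=\Theta+\rho(\phi_0-\Theta)\ \text{ on }\mathcal B,\qquad\phi=\Theta\ \text{ on }\{\|x\|>2\}. \tag{9}$$

The two definitions agree on the overlap, where $\Theta\ge16$. The function $(a,b)\mapsto b+\rho(a-b)$ is convex and nondecreasing in each variable. Hence $\phi$ is convex, and it is also Lipschitz, nonnegative and $C^1$. On the unit ball, $\phi=\phi_0-\frac12$.

**Dynamics.** Since $J_p^{-1}$ and $D\phi$ are continuous, every solution is $C^1$. In the unit ball,

$$|s'|^{p-2}s'=1-2s-\sum_j\partial_sB_j.$$

All the $I_j$ lie in $(0,1/8)$, and the right side lies in $[1/2,2]$ for $|s|\le1/8$. So $s$ increases there with speed between $2^{1-q}$ and $2^{q-1}$. Afterwards it is nondecreasing and never exceeds $1/2$.

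We have $y'=0$ unless $s\in I_j$ and $y\notin K_j$ for some $j$. In that case, since $(\kappa-1)(q-1)=1/2$,

$$y'=\big(\kappa4^{-\kappa}h_j^2\rho'\big)^{q-1}\,d_j(y)^{1/2}\;\frac{P_{K_j}y-y}{d_j(y)}, \tag{10}$$

where $\rho'$ is evaluated at the argument appearing in $B_j$.

Until $s$ leaves $I_j$, every nonzero velocity $y'$ points toward a point of the ball of radius $r_j$. So $\|y\|$ cannot increase while it exceeds $r_j$, and $\|y\|\le r_j$ during this whole period. In particular, the solution never leaves the unit ball. For large $j_0$, this proves the first two assertions.

On entering $I_j$, we have $d_j(y)\le2r_j$. During the crossing, (10) gives

$$\frac d{dt}d_j(y)=-\|y'\|. \tag{11}$$

The solution spends time at least $ch_j$ in the region $|s-s_j|\le h_j$, where $\rho'=1$. There $\sqrt{d_j(y)}$ decreases at rate $c'h_j^{2(q-1)}$ until it vanishes. Here $c,c'>0$ depend only on $p$. For large $j_0$ we have $\sqrt{2r_j}<cc'h_j^{2q-1}$ for all $j\ge j_0$, so $y$ reaches $K_j$.

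By (11), the length of the path of $y$ equals its initial distance from $K_j$. Its endpoint is therefore the nearest point of $K_j$. ∎

Now let $E$ be a smooth, strictly convex, non-Euclidean space of dimension three. Take $e,L,\xi_1,\dots,\xi_M$ from Lemma 3. Let $(Y,Z)$ be either $(E,\mathbb Re)$ or $(\ell^p(E),\ell^p(\mathbb Re))$. In both cases $Y$ is uniformly convex and uniformly smooth, by Day's theorem [Da] and duality.

**Proposition 5.** *There is $n_0$ with the following property. For $n\ge n_0$, let $D_n$ be a nonempty closed convex subset of the unit ball of $Z$, and let $z_n$ be a point of that ball. Then there is a convex Lipschitz $C^1$ function $\phi\ge0$ on $\mathbb R\oplus_pY$ whose solutions from $0$ pass through consecutive stages $\dots,n_0+1,n_0$, for as long as they exist. At the end of stage $n$ we have $y=L^{-n}x_n$, where*

$$x_n=P_{D_n}(2x_{n+1}+z_n). \tag{12}$$

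*Proof.* Let $V_i\subset Y$ be $\ker\xi_i$ or $\ell^p(\ker\xi_i)$, respectively. The nearest-point map $P_{V_i}$ applies $P_{\xi_i}$ in each coordinate. So it is linear with norm at most $2$, and $P_{V_M}\cdots P_{V_1}=2L\,\mathrm{id}$ on $Z$.

Put $c_n=L^{-n}z_n/(1-2L)$. Stage $n$ consists of the following sets, in this order:

$$K_{n,i}=c_n+\{y\in V_i:\|y\|\le2^{M+1}L^{-n}\}\quad(1\le i\le M),\qquad K_{n,M+1}=L^{-n}D_n.$$

Index them by $j=(M+1)(n+1)-i$, and apply Lemma 4 with $r_j=(2^{M+1}+1)L^{-n}$.

Stage $n$ starts from $y=L^{-n-1}x_{n+1}$ with $x_{n+1}\in D_{n+1}$. So $y-c_n\in Z$ and $\|y-c_n\|\le2L^{-n}$. The norm constraints in the first $M$ sets therefore do not affect the projections. These $M$ projections produce

$$c_n+2L(y-c_n)=L^{-n}(2x_{n+1}+z_n).$$

The last projection gives (12). ∎

## 7. Proof of Theorem B

Take $Y=\ell^p(E)$, and identify $Z$ with $\ell^p$, with unit vectors $e_n$. Apply Proposition 5 with

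$$D_n=\{x\in\ell^p:\|x\|\le1,\ x(k)=0\text{ for }k<n\},\qquad z_n=2^{-n}e_n.$$

Suppose a solution exists on $[0,T]$ with $T>0$. Since $s(T)>0$, it completes all stages $n\ge n_1$, for some $n_1$. On the linear span of $D_n$, the map $P_{D_n}$ is the radial retraction. So (12) becomes

$$x_n=\frac{2x_{n+1}+2^{-n}e_n}{\max\{1,\|2x_{n+1}+2^{-n}e_n\|\}}\in D_n\qquad(n\ge n_1).$$

We show that no such sequence exists.

*Case 1: $\|x_n\|=1$ for infinitely many $n$.* If $\|x_{n+1}\|=1$, then $\|x_n\|=1$ and $\|x_n-x_{n+1}\|\le2^{-n}$. So $(x_n)$ is a Cauchy sequence of unit vectors. But $x_n\in D_n$ forces every coordinate of its limit to vanish, a contradiction.

*Case 2: $\|x_n\|<1$ for all large $n$.* Then $x_n=2x_{n+1}+2^{-n}e_n$ for all large $n$. For such $n$ and every $k\ge n$,

$$x_n(k)=2^{k-n}x_k(k)=2^{-n}.$$

This contradicts $x_n\in\ell^p$.

Hence there is no solution from $0$ in $\mathbb R\oplus_p\ell^p(E)$. It remains to choose $E$.

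**The spaces $L^p$.** For $p\ne2$, take $E=\ell_p^3$. Then $\mathbb R\oplus_p\ell^p(E)$ is isometric to $\ell^p$, and we obtain an example $\phi$ on $\ell^p$.

In an infinite-dimensional $L^p(\mu)$, choose nonnegative unit vectors $f_k$ with disjoint supports. Put $\Pi u=(\int uf_k^{p-1}d\mu)_k$. By Hölder's inequality, $\Pi:L^p\to\ell^p$ is bounded. For the energy $\phi\circ\Pi$, equation (1) reads

$$|u'|^{p-2}u'=-\sum_k\partial_k\phi(\Pi u)f_k^{p-1}.$$

Thus $u'=\sum_kc_kf_k$ with $|c_k|^{p-2}c_k=-\partial_k\phi(\Pi u)$. So $\Pi u$ would be a solution in $\ell^p$, which is impossible.

**Hilbert space.** For $p=2$, take $E=\mathbb R^3$ with

$$\tfrac12\|v\|^2=\tfrac12|v|^2+t\,v_1^4/|v|^2.$$

The function $v_1^4/|v|^2$ is not quadratic, and its gradient is Lipschitz. For small $t>0$ we get a smooth, strictly convex, non-Euclidean norm. The space $\mathbb R\oplus_2\ell^2(E)$ is $\ell^2$ with an equivalent norm. Its map $J_2$ acts block by block, so $J_2-\mathrm{id}$ has Lipschitz constant $O(t)$. ∎

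## 8. Proof of Theorem C

Take $Y=E=\ell_p^3$, so that $X=\ell_p^4$. Identify $Z=\mathbb Re$ with $\mathbb R$, and let $D_n=[-1,1]$. For $z=(z_n)$ in the compact metrizable space $\mathcal Z=\prod_{n\ge n_0}\{-1,0,1\}$, let $\phi_z$ be the function (9) supplied by Proposition 5.

The recursion (12) has two properties:

$$x_{n+1}=0\ \Longrightarrow\ x_n=z_n,\qquad\qquad x_{n+1}=\pm1\ \Longrightarrow\ x_n=\pm1. \tag{13}$$

The functions $\phi_z$ have a common Lipschitz constant. Since $0\le B_j\le3h_j^2$, they depend continuously on $z$ for uniform convergence.

**Step 1: compactness and continuity.** By the direct method and strict convexity, $W_\varepsilon$ has a unique minimizer $u_\varepsilon=(s_\varepsilon,y_\varepsilon)$. Its Euler–Lagrange equation is

$$J_p(u_\varepsilon'(t))=-\frac1\varepsilon\int_t^1e^{-(r-t)/\varepsilon}D\phi_z(u_\varepsilon(r))\,dr.$$

So the minimizers are Lipschitz, uniformly in $\varepsilon$ and $z$. If $u_\varepsilon\to u$ uniformly along a sequence $\varepsilon\to0$, the right side tends to $-D\phi_z(u(t))$ for every $t<1$. By dominated convergence, $u$ solves (1).

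The same conclusions hold for the piecewise affine interpolants of the minimizing movement scheme, because

$$J_p\big((u^k-u^{k-1})/\tau\big)=-D\phi_z(u^k).$$

For fixed $\varepsilon$ or $\tau$, the approximation depends continuously on $z$. Indeed, under uniform convergence of the energies, every cluster point of minimizers is a minimizer, and the minimizer is unique.

**Step 2: finitely supported $z$.** Suppose that $z_n\ne0$ and $z_k=0$ for all $k>n$. We claim that

$$y_\varepsilon(1)\to z_nL^{-n_0}e, \tag{14}$$

and that the same holds for minimizing movements.

Let $s_*$ be the left endpoint of the first interval of stage $n$. All sets in the preceding stages are symmetric about $0$. So for $s\le s_*$ the convex function $\phi_z(s,\cdot)$ is even, and

$$\phi_z(s,0)\le\phi_z(s,y). \tag{15}$$

Let $(s,y)$ be any subsequential limit. Let $t_*$ be the time at which $s(t_*)=s_*$, and fix $0<t_1<t_2<t_*$. Along the subsequence, eventually $s_\varepsilon\le s_*$ on $[0,t_2]$. Comparing $u_\varepsilon$ with $(s_\varepsilon,0)$ and using (15) gives

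$$\frac\varepsilon p\int_0^1e^{-t/\varepsilon}\|y_\varepsilon'\|^pdt\le\int_{t_2}^1e^{-t/\varepsilon}\big(\phi_z(s_\varepsilon,0)-\phi_z(u_\varepsilon)\big)dt\le C\varepsilon e^{-t_2/\varepsilon}.$$

Therefore

$$\int_0^{t_1}\|y_\varepsilon'\|^pdt\le pCe^{-(t_2-t_1)/\varepsilon}\to0,$$

and so $y=0$ on $[0,t_*]$. For minimizing movements, (15) gives $y^k=0$ by induction as long as $s^k\le s_*$, and the same conclusion follows.

Thus $x_{n+1}=0$ for the limit solution. By (13), $x_{n_0}=z_n$. All stages end before time $1$, so $y(1)=z_nL^{-n_0}e$. This holds for every subsequential limit, which proves (14).

**Step 3: Baire's theorem.** For $k\ge1$, consider

$$\mathcal O_k^\pm=\big\{z\in\mathcal Z:\ \|y_\varepsilon(1)\mp L^{-n_0}e\|<1/k\ \text{ for some }\varepsilon<1/k\big\}.$$

These sets are open by Step 1. They are dense by Step 2, since any finite string can be continued by $\pm1,0,0,\dots$. The same holds for the analogous sets defined by minimizing movements.

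By Baire's theorem, some $z$ lies in all these sets. For $\phi_z$, the $y$-component of each approximation at time $1$ has both $L^{-n_0}e$ and $-L^{-n_0}e$ as cluster points. ∎

By Step 1, these cluster points come from solutions. So Theorem C also gives non-uniqueness for a $C^1$ energy.

**Consequences for elliptic regularization.** The approximations stay in a fixed ball. Adding $(\|x\|-R)_+^p$ to $\phi$, with $R$ large, therefore does not change them. The resulting energy satisfies hypotheses (A1)–(A4) of [AM]. So the passage to a subsequence in the convergence theorems there cannot be omitted, even for convex energies in finite dimension.

Now let $\Omega$ be a bounded smooth domain and $1<m<\infty$. With $\phi$ from Theorem C, consider the system

$$|\partial_tu_i|^{p-2}\partial_tu_i-\Delta_mu_i+\partial_i\phi(u)=0\quad\text{in }\Omega\times(0,1),\qquad i=1,\dots,4,$$

with homogeneous Neumann conditions and zero initial data. Its WED functional is $\int_\Omega W_\varepsilon(u(x,\cdot))\,dx$ plus a nonnegative gradient term. Its unique minimizer is therefore the spatially constant function $u_\varepsilon(t)$. Hence the WED minimizers of this system do not converge as $\varepsilon\to0$.
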